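\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\Q}{\mathcal Q}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\co}{\operatorname{co}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\eop}{\hfill$\square$\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{\bf Generic Regularity of Entropy Solutions\\
to a Scalar Conservation Law without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study entropy solutions of $u_t+f(u)_x=0$ when the flux has an arbitrary number of inflection points. For every real analytic flux, and for a generic smooth flux, we prove that generic smooth initial data yield a piecewise smooth solution. On a bounded domain there are finitely many shock curves, and these merge, split, or turn into contact discontinuities only finitely many times. If both the flux and the data are analytic, the solution is piecewise analytic, with no genericity assumption. The proof combines a linearization in characteristic coordinates with Thom's transversality theorem and with finiteness results from o-minimal geometry.
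\end{abstract}

\section{Introduction}

We consider the Cauchy problem for a scalar conservation law
\begin{equation}\label{claw}
u_t+f(u)_x=0,\qquad u(0,x)=u_0(x),\qquad\qquad t\geq 0,\quad x\in\R.
\end{equation}
The flux need not be convex. Our only hypothesis is
\begin{itemize}
\item[{\bf (A)}] The function $f\in\C^\infty(\R)$ is not affine and belongs to a quasianalytic class.
\end{itemize}
Quasianalytic classes are recalled in Section~2.1. The hypothesis holds for every non-affine real analytic flux, such as a polynomial or the Buckley--Leverett flux with gravity. By Lemma~\ref{l:gen} below, it also holds for all $f$ in a residual subset of $\C^\infty(\R)$. It puts no bound on the number or the order of the inflection points.

For bounded $u_0$, the problem (\ref{claw}) has a unique entropy solution \cite{Dbook}. We call this solution {\it piecewise smooth} on a rectangle $[0,T]\times[-R,R]$ if, within this rectangle,
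\begin{itemize}
\item[(i)] $u$ is $\C^\infty$ outside finitely many points and finitely many $\C^\infty$ arcs;
\item[(ii)] the jump set $\{(t,x);\ u(t,x-)\neq u(t,x+)\}$ is a disjoint union of finitely many points and finitely many open $\C^\infty$ arcs $x=\gamma(t)$;
\item[(iii)] along each arc in (ii) the states $u^\pm=u(t,\gamma(t)\pm)$ are $\C^\infty$, and each of the quantities $f'(u^\pm)-\dot\gamma$ vanishes either everywhere or nowhere.
\end{itemize}
Replacing $\C^\infty$ by ``analytic'' one obtains the notion of a {\it piecewise analytic} solution. Let $\C_b^\infty$ denote the Fr\'echet space of smooth functions which are bounded together with each of their derivatives. We shall prove the following.

\begin{theorem}\label{t:1}
Assume {\bf (A)}. There is a residual set $\mathcal D\subset\C^\infty_b(\R)$ such that, for every $u_0\in\mathcal D$, the entropy solution of (\ref{claw}) is piecewise smooth on every rectangle $[0,T]\times[-R,R]$. The same is true with the Schwartz space in place of $\C_b^\infty(\R)$.
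\end{theorem}

\begin{theorem}\label{t:2}
Let $f$ be real analytic and not affine. Let $u_0$ be bounded and real analytic, or more generally analytic up to the endpoints on each interval of a locally finite partition of $\R$. Then the entropy solution of (\ref{claw}) is piecewise analytic on every rectangle $[0,T]\times[-R,R]$.
\end{theorem}

For a uniformly convex flux, generic piecewise smoothness is a theorem of Schaeffer \cite{S}. See \cite{TT} for bounds on the number of shocks, \cite{BN} for balance laws, and \cite{CS} for its failure for systems. Dafermos \cite{D85} extended the theorem to fluxes with one inflection point, and this is the closest earlier result. Without convexity, piecewise smooth solutions were constructed in various settings in \cite{Ba,Gk,IK,J}, while \cite{BM,BY} describe general solutions in terms of countably many curves. To our knowledge, generic finiteness has remained open for fluxes with two or more inflection points.

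The new difficulty is that a shock can split. One of the two parts is then a contact discontinuity, which emits characteristics tangentially. The emitted waves steer other shocks, which may merge, split again and emit further waves. One has to show that such events cannot accumulate at a given time, either from the past or from the future.

Our strategy has points in common with the work of Bressan and Chen \cite{BC} on the variational wave equation. They pass to characteristic coordinates, where the singularities unfold, and apply Thom's theorem only to smooth objects. Here we use the state $v=u$ as an independent variable on each interval of monotonicity. The Legendre transform $\Psi$ of a primitive of $u$ then solves the linear equation $\Psi_t=f(v)$, subject to a convexity constraint. In contrast with \cite{BC}, the constraint keeps producing new data for the linear equation, so we do not have a finite list of degeneracies to avoid. We therefore apply transversality to all multijets of $u_0$ at once, adapting an argument of Le Gal \cite{LG}. This places $f$ and $u_0$ in a common o-minimal structure. Most of the paper is devoted to showing that the entropy solution is then definable in the Pfaffian closure \cite{Sp} of this structure. For Hamilton--Jacobi equations arising in optimal control, where a variational formula is available, results on subanalytic solutions can be found in \cite{Tr}.

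Section~2 derives the equations in characteristic coordinates and recalls what we need about definable sets. In Section~3 we determine where a characteristic can originate. Section~4 contains the main finiteness argument, and Section~5 the transversality argument. The two theorems are proved in Section~6. In Section~7 we show that, in a generic family of initial data, every member yields a piecewise smooth solution.

We do not claim that $\mathcal D$ is open. Nor do we treat each individual $\C^\infty$ flux, so the theorems in \cite{D85,S} are not special cases of Theorem~\ref{t:1}.

\section{Review of the main equations}

In Sections 2--4 the flux is smooth and all zeros of $f''$ have finite order. The function $u_0$ is bounded, has finitely many intervals of monotonicity, and is constant near $-\infty$ and near $+\infty$. All states are taken in a fixed compact neighborhood of the range of $u_0$, an interval on which $|f'|\leq L$. The {\it inflection points}, where $f''$ changes sign, cut it into finitely many closed {\it convex intervals} and {\it concave intervals}, on which $f$ is strictly convex or strictly concave. We write $\ell_v$ for the affine function tangent to $f$ at $v$, and $\co_I g$ for the convex envelope of $g$ on $I$.

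The map $t\mapsto u(t,\cdot)$ is continuous into ${\bf L}^1_{loc}$, with values in $BV$. Let $\vp$ be the Lipschitz function with $\vp_x=u$, $\vp_t=-f(u)$, $\vp(0,0)=0$. We recall \cite{Dbook} that along any Lipschitz curve $x=X(t)$, for a.e.~$t$, the states $u^\pm=u(t,X(t)\pm)$ satisfy
\begin{equation}\label{RH}
\frac d{dt}\vp(t,X(t))=u^\pm\dot X-f(u^\pm),
\end{equation}
and the jump, if there is one, is {\it admissible}. This means that between $u^-$ and $u^+$ the graph of $f$ lies above its chord if $u^-<u^+$, and below it if $u^->u^+$. The slope of the chord is $\dot X$, hence $f'(u^+)\leq\dot X\leq f'(u^-)$.

Let $\G(t)$ be the graph of $u(t,\cdot)$, completed by vertical segments at the jumps and oriented from left to right.

\begin{lemma}\label{l:order}
Let $s<t$ and let $(x_1,v_1),\dots,(x_n,v_n)$ be points of $\G(t)$, listed in order. Then $\G(s)$ contains points $(y_1,v_1),\dots,(y_n,v_n)$, in this order, with $|x_i-y_i|\leq L(t-s)$.
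\end{lemma}

\noindent{\bf Proof.} Assume first that $u(s,\cdot)$ is piecewise monotone. Round its values to a grid, and consider the polygonal approximations \cite{D72} starting at time $s$. They have the stated property. Indeed, fronts travel with speed at most $L$, and at an interaction a path from $u^-$ to $u^+$ is replaced by the monotone one. As the mesh tends to zero, the approximate graphs at time $s$ converge uniformly to $\G(s)$, in suitable parametrizations. At time $t$, by ${\bf L}^1_{loc}$ convergence, the given points are limits of ordered points on the approximate graphs. We conclude by compactness. Taking $s=0$ we see that $u(t,\cdot)$ is piecewise monotone for every $t$, so the initial assumption always holds.\eop

A {\it lap} is a maximal arc of $\G(t)$ on which the state is monotone and not constant. Let $N=N(t)$ be the number of laps. The $j$-th lap runs from a value $e_{j-1}(t)$ to a value $e_j(t)$, and we call $I_j(t)$ its range. Notice that $N$ is the largest integer for which $\G(t)$ contains ordered points $P_0,\dots,P_N$ whose values go strictly up and down in alternation. In any such sequence, $P_i$ lies on lap $i$ or on lap $i+1$.

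By Lemma~\ref{l:order}, $N(t)$ is therefore nonincreasing. While it is constant, each lap keeps its direction, the intervals $I_j(t)$ shrink as $t$ increases, and $e_0,e_N$ are constant. Alternating sequences persist approximately under small ${\bf L}^1_{loc}$ perturbations, hence $N$ and the $e_j$ are right continuous.

A {\it slab} is a time interval $[t_0,t_1)$ on which $N$ is constant and, for each $j$, the set of inflection points interior to $I_j(t)$ does not change. Every $t^*\geq0$ is the left endpoint of a slab, and every $t^*>0$ is the right endpoint of a slab.

From now on we fix a slab and an increasing lap, with index $j$ and range $I(t)=[m(t),M(t)]$. Decreasing laps are reduced to this case by $u\mapsto -u$. The two ends of a lap are exchanged by $(x,u)\mapsto(-x,-u)$. In both cases the flux is changed accordingly.

For $v$ interior to $I(t)$, let $[X^-(t,v),X^+(t,v)]$ be the set of all $x$ such that $(x,v)$ lies on the lap. Define
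\begin{equation}
\Psi(t,v)\doteq vX^\pm(t,v)-\vp\bigl(t,X^\pm(t,v)\bigr),\qquad\qquad
\Theta(t,v)\doteq\Psi(t,v)-tf(v).
\end{equation}
The function $\Psi(t,\cdot)$ is convex, with subdifferential $[X^-,X^+]$, and extends to a Lipschitz function on $I(t)$. It is affine on an interval precisely when this interval is covered by a jump. A value interior to $I(t)$ is {\it free} at time $t$ if it is not interior to a jump of the lap. Let $H(t,\cdot)$ be obtained from $f$ by replacing it with its chord over each jump of the lap.

Level curves were used in a similar way in \cite{BM,BY}. When $I(t)$ is constant, (\ref{sand}) below reduces to Hopf's formula \cite{H}.

\begin{lemma}\label{l:psi}
Let $s<t$ lie in the slab.
\begin{itemize}
\item[(i)] For $v$ interior to $I(t)$ one has $|X^\pm(t,v)-X^\pm(s,v)|\leq L(t-s)$.
\item[(ii)] For a.e.~$r$, all jumps are admissible and $\Psi_t(r,v)=H(r,v)$ for all $v\in I(r)$, as a left derivative.
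\item[(iii)] On $I(t)$ one has
\begin{equation}\label{sand}
\co_{I(s)}\bigl(\Psi(s,\cdot)+(t-s)f\bigr)\leq\Psi(t,\cdot)\leq\Psi(s,\cdot)+(t-s)f.
\end{equation}
In particular, $\Theta$ is nonincreasing in time.
\item[(iv)] Set $\delta=(t-s)/\nu$ and $r_n=s+n\delta$ for $0\leq n\leq\nu$, and define
\begin{equation}\label{scheme}
\psi_0\doteq\Psi(s,\cdot),\qquad\qquad\psi_n\doteq\co_{I(r_n)}(\psi_{n-1}+\delta f).
\end{equation}
Then $0\leq\psi_n-\Psi(r_n,\cdot)\leq2\delta\|f\|_\infty$ on $I(r_n)$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.} {\bf 1.} Apply Lemma~\ref{l:order} to a point $(x,v)$ of the lap, together with $N+1$ points carrying the values $e_i(t)$. The resulting point $(y,v)\in\G(s)$ lies between a point with value $m(t)$ on lap $j-1$ or $j$, and a point with value $M(t)$ on lap $j$ or $j+1$. Since $m(t)<v<M(t)$, it lies on lap $j$. Hence
$$X^-(s,v)\leq X^-(t,v)+L(t-s),\qquad X^+(s,v)\geq X^+(t,v)-L(t-s).$$
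The other two inequalities follow from $X^\pm(\cdot,v)=\lim_{w\to v\pm}X^\mp(\cdot,w)$.

\step{2.} For rational $v$, the identity in (ii) is (\ref{RH}) along $X^-(\cdot,v)$. Every jump contains a rational value, so for a.e.~$r$ all jumps are admissible. By (i), the time difference quotients of $\Psi$ are $L$-Lipschitz in $v$, and so is $H$. This proves (ii) for all $v$. Since $H\leq f$, the upper bound in (\ref{sand}) follows.

\step{3.} Given an affine function $\ell$, set
$$\zeta(r)\doteq\min_{I(r)}\bigl\{\Psi(r,\cdot)+(t-r)f-\ell\bigr\}.$$
Because $I(r)$ shrinks and $\Psi$ is Lipschitz in time, $\zeta(r)+Cr$ is nondecreasing for some $C$. Let $r$ be as in (ii). Over a jump the function being minimized lies above its chord, so there is a minimizer where $H=f$. Using it as a competitor at times $r'<r$ we get $\zeta(r')\leq\zeta(r)+o(r-r')$. Thus $\dot\zeta\geq0$ a.e., and $\zeta(t)\geq\zeta(s)$. As $\ell$ is arbitrary, this is the lower bound in (\ref{sand}).

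\step{4.} By induction, the upper bound in (\ref{sand}) gives $\Psi(r_n,\cdot)\leq\psi_n$, while the lower bound gives $\psi_n\leq\co_{I(r_n)}(\Psi(r_n,\cdot)+\delta f)+\delta\|f\|_\infty$. This proves (iv).\eop

\subsection{Definable sets}

An {\it o-minimal structure} is a family of subsets of the spaces $\R^n$, called {\it definable}, which contains the semialgebraic sets, is closed under Boolean operations, products and projections, and whose members in $\R$ are the finite unions of points and intervals. A function is definable if its graph is. We use freely the monotonicity theorem, the notion of dimension, and the decomposition into finitely many $\C^1$ cells \cite{vdD}. In particular, a definable function of one variable is $\C^1$, of constant sign, and constant or strictly monotone, on a one-sided neighborhood of any point.

A {\it quasianalytic class} \cite{BMV,RSW} assigns to each open set $\Omega\subset\R^n$ an algebra $\Q(\Omega)\subset\C^\infty(\Omega)$, membership being a local property. The class must contain the polynomials and be closed under composition, under local inversion of maps with invertible Jacobian, and under division by $x_i-a$ of functions vanishing on $\{x_i=a\}$. Moreover, a function in $\Q$ with zero Taylor series at a point must vanish near that point. Thus {\bf (A)} implies that the zeros of $f''$ have finite order. We need three known results.
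\begin{itemize}
\item[{\bf (D1)}] The restrictions to compact boxes of the functions in a quasianalytic class generate an o-minimal structure with $\C^\infty$ cell decomposition \cite{RSW}. For the class of analytic functions, this structure has analytic cell decomposition \cite{DM}.
\item[{\bf (D2)}] Every o-minimal structure is contained in an o-minimal structure, its {\it Pfaffian closure}, with the following property \cite{Sp}. If $F$ is a definable $\C^1$ function on an open cell $B\subset\R^2$, then every solution of $\dot X=F(t,X)$ on an open interval, with graph in $B$, is definable.
\item[{\bf (D3)}] If an o-minimal structure has $\C^\infty$ cell decomposition, or analytic cell decomposition, then so does its Pfaffian closure \cite{LS}.
\end{itemize}
Until the end of Section~4, ``definable'' refers to a fixed Pfaffian closure, in which the restriction of $f$ to our interval of states is definable. The next lemma is a variant of Khovanskii's use of Rolle's theorem.

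\begin{lemma}\label{l:ode}
Let $F$ be a definable function on a subset of $\R^2$.
\begin{itemize}
\item[(i)] Let $\Gamma\subset\R^2$ be definable, with $\dim\Gamma\leq1$. Let $X$ be Lipschitz on an interval, and assume that for a.e.~$t$ either $(t,X(t))\in\Gamma$ or $\dot X=F(t,X)$. Then $X$ is definable.
\item[(ii)] For every definable function $\gamma(t)$ there is a finite set $S$ with the following property. If $[r,r']\cap S=\emptyset$, a Lipschitz solution of $\dot X=F(t,X)$ which agrees with $\gamma$ at $r$ and $r'$ coincides with $\gamma$ on $[r,r']$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.} Extend $F$ by zero, and in case (ii) let $\Gamma$ be the graph of $\gamma$. Choose a finite set $S$ so that, over each component $\Delta$ of $\R\setminus S$, the set $\Gamma$ is covered by the graphs of definable $\C^1$ functions $\gamma_1<\dots<\gamma_n$, and $F$ is $\C^1$ off these graphs. After enlarging $S$, the function $F-\dot\gamma_i$ has a constant sign (possibly zero) on a thin band immediately above $\gamma_i$, and likewise below.

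Suppose $X>\gamma_i$ on $(r,r')$, with equality at $r,r'\in\Delta$. Near both endpoints the curve lies in the thin band, so $\dot X-\dot\gamma_i$ has the same sign near $r$ and near $r'$. This is impossible. The same holds below $\gamma_i$, hence $\{t\in\Delta;\ X=\gamma_i\}$ is connected. This proves (ii). It also divides the domain of $X$ into finitely many intervals, on each of which either $X=\gamma_i$ or {\bf (D2)} applies.\eop

In particular, primitives of bounded definable functions are definable.

\begin{lemma}\label{l:sheet}
Let $\Sigma\subset\R^3$ be definable, with $\dim\Sigma\leq2$.
\begin{itemize}
\item[(i)] If the graph of $\vp$ over a definable open set lies in $\Sigma$, then $\vp$ is definable on this set.
\item[(ii)] There is a definable set $\Gamma\subset\R^2$, with $\dim\Gamma\leq1$, which contains every jump point $(t,x)$ such that $(t,x',\vp(t,x'))\in\Sigma$ for points $x'$ accumulating at $x$ from both sides.
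\end{itemize}
\end{lemma}

\noindent{\bf Proof.} Take a cell decomposition, and let $\Gamma$ be the union of the non-open cells in the plane. Over each open cell, $\Sigma$ consists of the graphs of $\C^1$ functions $\vp_1<\dots<\vp_n$. In case (i), by continuity $\vp$ equals one of them on the whole cell. In case (ii), if $(t,x)\notin\Gamma$, then $\vp=\vp_i$ at $x$ and at all the nearby points $x'$, for a single $i$. Hence $u(t,x\pm)=\partial_x\vp_i(t,x)$, and there is no jump.\eop

\section{Families of characteristics}

To a point $(x,v)\in\G(t)$ we associate its {\it characteristic}
\begin{equation}
(v,y,c)\doteq\bigl(v,\ x-tf'(v),\ vx-tf(v)-\vp(t,x)\bigr).
\end{equation}
If $u(t,\cdot)$ is continuous at $x$, we denote this triple by $\chi(t,x)$. Let $\LL(t)\subset\R^3$ be the curve formed by the characteristics of all points of $\G(t)$. It is definable whenever $\vp(t,\cdot)$ is.

An {\it inner point} of our lap is a point $(t,x)$ on the lap where $u(t,\cdot)$ is continuous and $v=u(t,x)$ is interior to $I(t)$. At such a point $c=\Theta(t,v)$. Observe that if $\tau\leq t$ and $\Theta(\tau,v)=\Theta(t,v)$, then $\Theta(\tau,\cdot)$ touches $\Theta(t,\cdot)$ from above at $v$. Comparing subdifferentials we find
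\begin{equation}\label{back}
[X^-(t,v),X^+(t,v)]-(t-\tau)f'(v)\ \subseteq\ [X^-(\tau,v),X^+(\tau,v)],
\end{equation}
and hence $\chi(t,x)\in\LL(\tau)$.

We say that $v$ is {\it trapped} at time $t$ if it is interior to an interval $[p,q]\subseteq I(t)$ where $\Psi(t,\cdot)$ is affine, and $f(v)$ lies strictly above the chord of $f$ over $[p,q]$. Free values are not trapped.

\begin{lemma}\label{l:trap}
(i) If $v$ is free at time $t$ and $\Theta(\tau,v)=\Theta(t,v)$, then $v$ is not trapped at any time in $[\tau,t]$.

(ii) Let $\Psi(s,\cdot)$ be affine on $[a,b]$ and let $t\geq s$. If $v\in(a,b)$ is interior to $I(t)$ and is not trapped at time $t$, then $\ell_v\leq f$ on $[a,b]\cap I(t)$.
\end{lemma}

\noindent{\bf Proof.} {\bf 1.} Let $v$ be trapped at a time $r\in[\tau,t)$. We can take $[p,q]$ interior to $I(r)$, hence contained in $I(r')$ for $r'>r$ close to $r$. The upper bound (\ref{sand}) at $p$ and $q$, together with the convexity of $\Psi(r',\cdot)$, gives $\Theta(r',v)<\Theta(r,v)$. But $\Theta(\cdot,v)$ is constant on $[\tau,t]$.

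\step{2.} Consider the scheme (\ref{scheme}), and let $O_n$ be the subset of $[a,b]\cap I(r_n)$ where $f$ exceeds its convex envelope on this interval. These open sets decrease with $n$. We claim that $\psi_n$ is affine on each component $(p,q)$ of $O_n$. This is clear for $n=0$. By induction, $\psi_{n-1}$ is affine on $[p,q]$, so $\psi_{n-1}+\delta f$ lies strictly above its chord on $(p,q)$. Its convex envelope $\psi_n$ is therefore affine there. Letting $\nu\to\infty$, we see that every value where $f>\co_{[a,b]\cap I(t)}f$ is trapped at time $t$. This proves (ii).\eop

The states that can be joined to a left state $\mu$ by an upward contact discontinuity, tangent on its right, form the set
\begin{equation}
V(\mu)\doteq\bigl\{v>\mu\,;\ \ell_v\leq f\hbox{ on }[\mu,v],\quad\ell_v(\mu)=f(\mu)\bigr\}.
\end{equation}
If $v\in V(\mu)$, there is a convex interval $[z,z']$ with $\mu<z<v\leq z'$. If $v<v'$ both lie in $V(\mu)$, then $f'(v')\leq f'(v)$. Hence each convex interval contains at most one point of $V(\mu)$.

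\medskip
\noindent{\bf Definition.} An inner point $(t,x)$ with value $v$ is {\it old} if $\Theta(t_0,v)=\Theta(t,v)$. It is {\it left-born} at the time $\tau\in(t_0,t]$ if
\begin{itemize}
\item[(a)] $\Theta(\tau,v)=\Theta(t,v)$;
\item[(b)] at time $\tau$ the lap has a jump at $x-(t-\tau)f'(v)$, from $m(\tau)$ to a state $\geq v$;
\item[(c)] $v\in V(\mu)$ for some $\mu\in[m(\tau-),m(\tau)]$, and $m$ is not constant on any neighborhood of $\tau$.
\end{itemize}
We then speak of a {\it left birth} at time $\tau$, with value $v$. {\it Right-born} points are defined symmetrically. The three properties need not exclude each other.

\begin{lemma}\label{l:birth}
Every inner point is old, left-born, or right-born.
\end{lemma}

\noindent{\bf Proof.} {\bf 1.} Use the scheme (\ref{scheme}) on $[t_0,t]$, and for $n\geq1$ let $C_n\subseteq I(r_n)$ be the contact set $\{\psi_n=\psi_{n-1}+\delta f\}$. Let $v_\nu$ maximize $wx-(\psi_{\nu-1}+\delta f)(w)$ over $w\in I(t)$. Then $v_\nu\in C_\nu$ and $x\in\partial\psi_\nu(v_\nu)$. Since $v$ is the only maximizer of $wx-\Psi(t,w)$, we have $v_\nu\to v$.

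Let $n<\nu$ be the largest index such that $v_\nu\notin C_n$, with $n=0$ if there is none. Going backward through the later steps we obtain
$$\psi_n(v_\nu)=\psi_\nu(v_\nu)-(t-r_n)f(v_\nu),\qquad x-(t-r_n)f'(v_\nu)\in\partial\psi_n(v_\nu).$$
Along a subsequence $r_n\to\tau$, and the first identity yields (a). If $\tau=t_0$, the point is old.

\step{2.} Otherwise $n\geq1$, and $v_\nu$ lies in a component $(p,q)$ of $I(r_n)\setminus C_n$. There $\psi_n$ is affine and, since $\psi_{n-1}$ is convex, $f$ lies strictly above its chord. Hence $\ell_{v_\nu}>f$ at $p$ or at $q$. By symmetry, assume that this happens at $p$ along a subsequence. Since $v_\nu\in C_{n+1}$, we also have $\ell_{v_\nu}\leq f$ on $[p,q]\cap I(r_{n+1})$. Therefore $v_\nu\in V(\mu_\nu)$ for some $\mu_\nu$ with
$$m(r_n)\leq p<\mu_\nu\leq m(r_{n+1}).$$
Letting $\nu\to\infty$ and using the right continuity of $m$, we obtain (c). We also find that $\Psi(\tau,\cdot)$ is affine on $[m(\tau),v]$ with slope $x-(t-\tau)f'(v)$, which is (b).\eop

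\begin{lemma}\label{l:flat}
Let $t$ lie in the slab. If $u(t,\cdot)\equiv v$ near $x$, then $\chi(t,x)\in\LL(t_0)$. Consequently, $v$ is one of the finitely many values which $u(t_0,\cdot)$ takes on an interval.
\end{lemma}

\noindent{\bf Proof.} We may assume $N\geq1$. There are two cases.

CASE 1: $(t,x)$ is an inner point of some lap. If it were born at time $\tau$, then by (\ref{back}) the function $u(\tau,\cdot)$ would be constant near $x-(t-\tau)f'(v)$, against (b). Hence it is old.

CASE 2: $v$ is an end value, say $v=m(t)$. Let $\tau$ be the first time in the slab when $m(\tau)=v$. A convex envelope agrees with the function at the endpoints, so (\ref{sand}) gives $\Theta(\tau,v)=\Theta(t,v)$. Comparing one-sided derivatives at $v$ for the laps adjacent to $x$, we obtain the analogue of (\ref{back}) for the interval between them. Thus $\chi(t,x)=\chi(\tau,x')$, where $u(\tau,\cdot)\equiv v$ near $x'$. If $\tau=t_0$ we are done.

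If $\tau>t_0$, consider the level curves of the two adjacent laps at a value slightly larger than $v$. They enclose a neighborhood of $(\tau,x')$ where $u$ takes values in a single convex or concave interval. There, by the Lax--Oleinik formula, $u$ is constant along the backward characteristic lines from points near $(\tau,x')$. Hence $\chi(\tau,x')=\chi(s,x'')$ for some $s\in(t_0,\tau)$, with $u(s,\cdot)\equiv v$ near $x''$. Since $m(s)<v$, Case 1 applies.\eop

\section{Finiteness of the waves emitted in one lap}

Let $t^*$ be one of the endpoints of the slab $[t_0,t_1)$. In this section we assume that $\vp(t_0,\cdot)$ is definable and, if $t^*=t_1$, that $\vp(t,\cdot)$ is definable for every $t<t_1$. The letter $J$ denotes an open subinterval of the slab with endpoint $t^*$, which will be shrunk finitely many times. A family of points $(t,x)$ is {\it tame} if, for some $J$, the characteristics of those with $t\in J$ lie in a definable set of dimension $\leq1$.

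Let $z_1<\dots<z_k$ be the inflection points interior to $I(t)$. Let $K_0,\dots,K_k$ be the convex or concave intervals which meet the interior of $I(t)$, in increasing order.

\begin{lemma}\label{l:main}
Assume that the inner points of lap $j-1$ with values interior to $K_0$, and those of lap $j+1$ with values interior to $K_k$, form a tame family. Then the inner points of lap $j$ form a tame family.
\end{lemma}

Old points are tame, so only the births have to be studied. In particular we can assume $k\geq1$. Left-born values are larger than $z_1$, and right-born values are smaller than $z_k$.

\subsection{Proof of Lemma \ref{l:main}}

{\bf 1.} We first show that each end of the lap emits a single type of wave. Let $m^*=\lim_{t\to t^*}m(t)$. If $m$ is constant near $t^*$, after shrinking the slab toward $t^*$ there are no left births. Assume this is not the case, so that $m(t)\neq m^*$ on $(t_0,t_1)$.

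Only finitely many lines are tangent to the graph of $f$ at two points. Indeed, two convex or concave arcs have at most one such line, because the difference of their Legendre transforms is strictly monotone. Hence, for all but finitely many $\mu$,
\begin{equation}\label{strict}
f>\ell_v\quad\hbox{on }(\mu,v),\qquad\hbox{for every }v\in V(\mu).
\end{equation}
We shrink the slab so that, for $t\in(t_0,t_1)$, the value $m(t)$ stays in an open interval $W$ with endpoint $m^*$ having two properties. First, (\ref{strict}) holds for $\mu\in W$. Second, for each convex interval $K$, the set $V(\mu)\cap K$ is either empty throughout $W$, or a point $v_K(\mu)$ depending continuously on $\mu\in W$.

The map $v_K$ is strictly decreasing. Otherwise we could find $\mu<\mu'$ with $v=v_K(\mu)\leq v'=v_K(\mu')$, and (\ref{strict}) would give $f'(v')\leq\frac{f(v)-f(\mu')}{v-\mu'}<f'(v)$, against convexity. We also record that
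\begin{equation}\label{block}
\begin{array}{c}
\hbox{if $\ell_w\leq f$ on $I(\tau)$, and a left birth with value $v_K(\mu)$}\\
\hbox{occurs after time $\tau$, then $w\notin(\mu,v_K(\mu))$.}
\end{array}
\end{equation}
Indeed, the chord of $f$ over $[\mu,v_K(\mu)]\subseteq I(\tau)$ lies above $\ell_w$, and by (\ref{strict}) it lies strictly below $f$ in the interior.

Suppose that left births with values in two intervals $K<\widetilde K$ both occur in every subslab with endpoint $t^*$. Choose three of them, at times $s<\tau<r$, with values $\tilde v\in\widetilde K$, $v=v_K(\mu)$, and again a value in $\widetilde K$. By Lemma~\ref{l:trap}, $\ell_v\leq f$ on $[m(\tau),\min\{\tilde v,M(\tau)\}]$. On the other hand, by (\ref{strict}) we have $\ell_v>f$ at the point $v_{\widetilde K}(\mu)\leq\tilde v$. Hence $M(\tau)<\tilde v$, and $\ell_v\leq f$ on $I(\tau)$. The birth at time $r$ now contradicts (\ref{block}).

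After shrinking the slab once more, either there are no left births, or all of them have values in one convex interval $K$ and they occur in every subslab with endpoint $t^*$. In the second case we set
$$\hat v(\mu)\doteq v_K(\mu),\qquad\qquad A(\mu)\doteq f'(\hat v(\mu)).$$
For right births we obtain in the same way a convex interval $K'$ and functions $\hat w$ and $B=f'\circ\hat w$. As time increases, $\hat v(m(t))$ and $A(m(t))$ decrease, while $\hat w(M(t))$ and $B(M(t))$ increase. If both kinds of births occur, we can thus assume that one of the inequalities
\begin{equation}\label{alt}
\hat v(m(t))>\hat w(M(t)),\qquad\qquad\hat v(m(t))\leq\hat w(M(t))
\end{equation}
holds throughout $(t_0,t_1)$.

The slab now remains fixed. We choose $J$ so that every $t\in J$ is preceded by a birth of each kind that occurs. Let $\LL$ be a definable set of dimension $\leq1$ containing $\LL(t_0)$ and, for $t\in J$, the characteristics of the family in the hypothesis. In the next two steps we assume that left births occur.

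\step{2.} Consider an admissible jump $[u^-,u^+]$ of the lap at a time $t\in J$, with $u^-\leq z_1$. We claim that, if left-born points accumulate on its right side, then
\begin{equation}\label{contact}
u^-=m(t),\qquad u^+=\hat v(m(t)),\qquad\hbox{and the chord has slope }A(m(t)).
\end{equation}
Passing to the limit in (c), we find $\mu\in[m(t_0),m(t)]$ with $u^+\in V(\mu)\cap K$. Thus $f(u^-)\geq\ell_{u^+}(u^-)$, and admissibility forces equality. If $u^->\mu$, the line $\ell_{u^+}$ would be tangent to the graph at $u^-\in K_0$ and would meet it again at $\mu\in K_0$. This is impossible. Hence $u^-=\mu=m(t)$.

\step{3.} Next we describe the wave which enters from lap $j-1$. Let $W'\subseteq W$ be a small open interval with endpoint $m^*$, containing no zero of $f''$ and none of the values in Lemma~\ref{l:flat}. Over $W'$, the projection of $\LL$ on the $v$-$y$ plane consists of finitely many disjoint $\C^1$ graphs $y=\eta_i(v)$, with $\eta_i'/f''$ constant or strictly monotone. Except at finitely many times, the conditions
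\begin{equation}\label{feed}
v\in W',\qquad x=\eta_i(v)+tf'(v),\qquad\eta_i'(v)+tf''(v)\leq0
\end{equation}
have at most one solution $v=U_i(t,x)$. Indeed, the inequality defines an interval on which $\eta_i+tf'$ is strictly decreasing. The functions $U_i$ are definable. We shrink $J$ so that it avoids the exceptional times and $m(J)\subset W'$.

Suppose that at a time $t\in J$ our lap has a jump at $x$, with left state $m(t)$. By Lemma~\ref{l:flat}, the continuity points $x'<x$ close to $x$ are inner points of lap $j-1$, with values decreasing to $m(t)$ and different from it. They all satisfy $x'=\eta_i(v)+tf'(v)$ with the same $i$. Letting $x'\to x$ we get (\ref{feed}) for $v=m(t)$, that is,
\begin{equation}\label{mU}
m(t)=U_i(t,x).
\end{equation}
If $K_0$ is convex, these points are old, because a decreasing lap has births only in concave intervals. In this case only one graph is involved, namely $\eta=\theta'$, where $\theta$ is the function $\Theta(t_0,\cdot)$ of lap $j-1$. We then write $U$ for $U_i$.

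\step{4.} We show that the first alternative in (\ref{alt}) cannot occur. If it does, every right-born value is smaller than every left-born value. Choose a left birth, a right birth and a left birth, at times $s<\tau<r$, and let $w$ be the right-born value. By Lemma~\ref{l:trap}, $\ell_w\leq f$ on $[m(\tau),w]$. By the definition of a right birth, the same holds on $[w,M(\tau)]$. Hence (\ref{block}) gives $w\leq m(r)$, so that $K'=K_0$. Symmetrically, $K=K_k$. In particular $K_0$ and $K_k$ are convex. Step 3 thus provides a function $U$, and a similar function $\widetilde U$ for the wave entering from lap $j+1$.

At a left birth time $s$, all values in $(m(s),\hat v(m(s)))$ are trapped, by (\ref{strict}). At a right birth time $\tau$, so are all values in $(\hat w(M(\tau)),M(\tau))$. By Lemma~\ref{l:trap}(i), for $t\in J$ there are no old inner points. Therefore a single jump $[u^-,u^+]$, located on a Lipschitz curve $X(t)$, covers a neighborhood of $[z_1,z_k]$. The inner points on its right are left-born, and those on its left are right-born. Consider the sets
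$$O^+\doteq\{t\in J\,;\ u^+<M(t)\},\qquad\qquad O^-\doteq\{t\in J\,;\ u^->m(t)\}.$$
They are open by Lemma~\ref{l:psi}(i), and both accumulate at $t^*$. By (\ref{contact}) their intersection has measure zero, hence it is empty. By (\ref{contact}) and (\ref{mU}),
$$\dot X=A(U(t,X))\quad\hbox{a.e. on }O^+,\qquad\qquad\dot X=B(\widetilde U(t,X))\quad\hbox{a.e. on }O^-.$$

Define $\vp^-(t,x)\doteq Ux-tf(U)-\theta(U)$, and define $\vp^+$ in the same way from $\widetilde U$. For fixed $t$ these functions are defined on intervals, and $\vp^-_x=U<\widetilde U=\vp^+_x$. The equation $\vp^-=\vp^+$ thus has at most one solution $x=\gamma(t)$, and $\gamma$ is definable. For $t\in J\setminus(O^+\cup O^-)$, both $\vp^-$ and $\vp^+$ equal $\vp$ at $X(t)$. At such times
\begin{equation}\label{ends}
X(t)=\gamma(t),\qquad U(t,\gamma(t))=m(t),\qquad\widetilde U(t,\gamma(t))=M(t).
\end{equation}
Arbitrarily close to $t^*$ there are components of $O^+$ lying between two points of $O^-$. At their endpoints (\ref{ends}) holds, so by Lemma~\ref{l:ode}(ii) we have $X=\gamma$ on these components. By definability, $\dot\gamma=A(U(t,\gamma))$ for all $t\in J$ near $t^*$. Symmetrically, $\dot\gamma=B(\widetilde U(t,\gamma))$.

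From (\ref{ends}) we now get $A(m(t))=B(M(t))$ along a sequence $t\to t^*$. The left side is nonincreasing in time and the right side is nondecreasing. Hence $m$ is constant along this sequence, contradicting $m(t)\to m^*$, $m(t)\neq m^*$.

\step{5.} From now on left births occur, and either there are no right births or the second alternative in (\ref{alt}) holds. The case of right births alone is symmetric. For $t\in J$, all left-born and right-born points have values $\geq\hat v(m(t))$. The same is true of old points, because smaller values were trapped at an earlier left birth. Hence, on the Lipschitz curve $X_1(t)\doteq X^\pm(t,z_1)$, the lap has a jump with
\begin{equation}\label{end}
u^-=m(t),\qquad u^+\geq\min\{\hat v(m(t)),M(t)\}>z_1\qquad\hbox{for all }t\in J.
\end{equation}
We claim that $m$ is continuous on $J$. Two cases can occur.

CASE 1: $K_0$ is convex. Then $m(t)=U(t,X_1(t))$ on $J$. Both $m(t)$ and $m(t-)$ solve (\ref{feed}) at $(t,X_1(t))$, so they coincide.

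CASE 2: $K_0$ is concave. Suppose $m(\tau-)<v_1<v_2<m(\tau)$, and fix $v_0$ slightly larger than $m(\tau)$. Consider the level curves of lap $j-1$. Since $u(\tau,X_1(\tau)-)=m(\tau)$, as $s\to\tau-$ the levels in $[v_1,v_2]$ converge to $X_1(\tau)$, while the level $v_0$ stays away from it. For $s$ in some interval $[s_0,\tau)$, a jump of lap $j-1$ meeting $[v_1,v_2]$ would therefore be a downward jump inside $K_0$, which is not admissible. By Lemma~\ref{l:psi}(ii), the concave function $\Psi$ of lap $j-1$ satisfies $\Psi(s,\cdot)=\Psi(s_0,\cdot)+(s-s_0)f$ on $[v_1,v_2]$. As $f$ is strictly concave there, its slopes cannot all converge to $X_1(\tau)$. This contradiction proves the claim.

Since the graphs $\eta_i$ are disjoint, the index in (\ref{mU}) is now constant in both cases. Dropping it, we have
\begin{equation}\label{mU2}
m(t)=U(t,X_1(t)),\qquad X_1(t)=\eta(m(t))+tf'(m(t))\qquad\hbox{for all }t\in J.
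\end{equation}
If right births occur, symmetric statements hold for $X_k(t)\doteq X^\pm(t,z_k)$.

\step{6.} When both kinds of births occur and $K<K'$, we call $t\in J$ an {\it L-time} if the jump at $X_1(t)$ is admissible and right-born points accumulate on its right side. Symmetrically, $t$ is an {\it R-time} if the jump at $X_k(t)$ is admissible and left-born points accumulate on its left side. In all other situations there are no such times. By Lemma~\ref{l:pp} below and by symmetry, we can assume that $J$ contains no L-times.

Let $\Gamma$ be the set provided by Lemma~\ref{l:sheet} for
\begin{equation}\label{Sigma}
\Sigma(\LL)\doteq\bigl\{(t,\,x,\,vx-tf(v)-c)\,;\ \ x=y+tf'(v),\ \ (v,y,c)\in\LL\bigr\}.
\end{equation}
Points with characteristics in $\LL$ always accumulate on the left side of $X_1(t)$. By Lemmas \ref{l:birth} and \ref{l:flat}, for a.e.~$t\in J$ one of the following occurs on its right side.
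\begin{itemize}
\item Points with characteristics in $\LL$ accumulate. This includes the case $u^+=M(t)$. Then $(t,X_1(t))\in\Gamma$.
\item Left-born points accumulate. Then $\dot X_1=A(m(t))$, by (\ref{contact}).
\item Right-born points accumulate, and $K'=K$. Then $u^+\in K$ and $u^+\geq\hat v(m(t))$. Admissibility gives $f'(u^+)\leq\dot X_1\leq A(m(t))$, and by convexity equality holds throughout.
\end{itemize}
Thus $\dot X_1=A(U(t,X_1))$ a.e.~outside $\Gamma$. By Lemma~\ref{l:ode}, $X_1$ is definable on $J$. By (\ref{mU2}) so is $m$, and by (\ref{RH}) so is $\vp(t,X_1(t))$.

A point which is left-born at a time $\tau\in J$ has the same characteristic as the point $(X_1(\tau),\hat v(m(\tau)))\in\G(\tau)$. These characteristics form a definable curve. If $t^*=t_0$, this accounts for all left-born points with $t\in J$. If $t^*=t_1$, fix $t'\in J$. The points with $t>t'$ which were born before $t'$ have characteristics in $\LL(t')$, by (\ref{back}). In both cases the left-born points are tame.

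Finally, if right births occur, we add the characteristics of the left-born points to $\LL$ and repeat the argument for $X_k$. Only the analogues of the first two cases are now needed. Hence the right-born points are tame as well.\eop

\subsection{A shock cannot bounce infinitely many times}

In the situation that remains, a middle shock travels between the two end shocks. It merges with $X_1$, splits off, merges with $X_k$, splits off again, and so on.

\begin{lemma}\label{l:pp}
In the setting of steps 5 and 6 above, L-times and R-times cannot both accumulate at $t^*$.
\end{lemma}

\noindent{\bf Proof.} {\bf 1.} Assume that they do. At an L-time $r$, a value in $(m(r),\min K')$ is either trapped or belongs to $V(m(r))$. The sets $V(\mu)$, $\mu\in W$, are pairwise disjoint. A symmetric statement holds at R-times, for values in $(\max K,M(r))$. Let now $v$ be free at time $t$, with $\Theta(\tau,v)=\Theta(t,v)$. By Lemma~\ref{l:trap}(i), the interval $[\tau,t]$ cannot contain two L-times with different values of $m$ and also two R-times with different values of $M$.

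Hence, after shrinking $J$, there are no old inner points, and birth times tend to $t^*$ uniformly as $t\to t^*$. The left-born and right-born values then converge, respectively, to
$$v^*\doteq\lim_{t\to t^*}\hat v(m(t))\in K,\qquad\qquad w^*\doteq\lim_{t\to t^*}\hat w(M(t))\in K'.$$
Since $\hat v(m(t))<M(t)$, by (\ref{end}) an admissible jump at $X_1$ has speed at most $A(m(t))$. In particular, at an L-time
\begin{equation}\label{Lt}
f'(u^+)\leq A(m(t)),
\end{equation}
so that $f'(w^*)\leq f'(v^*)$. Applying Lemma~\ref{l:trap}(ii) to the jump at $X_k$ at an R-time, and to the free value $u^+$ at a later L-time, in the limit we get $\ell_{w^*}(v^*)\leq f(v^*)$. Symmetrically, $\ell_{v^*}(w^*)\leq f(w^*)$. These three inequalities imply $\ell_{v^*}=\ell_{w^*}$. Passing to a moving frame, we subtract this affine function from $f$. Then
$$f(m^*)=f(v^*)=f(w^*)=0,\qquad f'(v^*)=f'(w^*)=0,\qquad f\geq0\ \hbox{ on }K\cup K'.$$
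If $t^*=t_0$, then $A(m(t))<0$ while right-born values satisfy $f'\geq0$. This contradicts (\ref{Lt}). Hence $t^*=t_1$, and we shift time so that $t^*=0$.

\step{2.} The functions $a(t)\doteq A(m(t))$ and $b(t)\doteq-B(M(t))$ are positive and continuous, and decrease to zero as $t\to0-$. Writing $m=m(t)$, we have $m<m^*\leq v^*<\hat v(m)$. Hence
$$0<A(m)\leq\frac{-f(m)}{v^*-m}\leq\frac{-f(m)}{m^*-m}\,,$$
and in particular $f(m)<0$. Moreover $f'(m)\geq A(m)$. If $f'(m^*)>0$, then $A(m)/f'(m)\to0$. Otherwise $f$ has a zero of finite order $n\geq2$ at $m^*$, and the last quotient above equals $(1/n+o(1))f'(m)$. In both cases, near $t^*$,
\begin{equation}\label{23}
A(m)\leq\tfrac23f'(m).
\end{equation}
At no time in $J$ does a single jump cover the whole lap. Otherwise, by Lemma~\ref{l:trap}(ii), at a later L-time we would have $0\leq\ell_{u^+}(m)\leq f(m)<0$. The right state at $X_1$ thus lies in $K\cup K'$. Arguing in the same way for $X_k$, we get
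$$0\leq\dot X_1\leq a,\qquad\qquad-b\leq\dot X_k\leq0.$$
If left-born points accumulate on the left side of $X_k(\rho)$, then by a limiting argument the left state there is $v=\hat v(m(s))$ for some $s\leq\rho$, and
\begin{equation}\label{hit}
X_k(\rho)=X_1(s)+a(s)(\rho-s).
\end{equation}
Here $s\to0$ as $\rho\to0$. Hence $X_1$ and $X_k$ have the same limit at $t=0$, which we take as the origin of the $x$-axis. In the new coordinates (\ref{mU2}) still holds, with another definable function $\eta$.

\step{3.} We now compare $a(t)$, which is not known to be definable, with a definable function. By (\ref{mU2}) and (\ref{23}), $m$ cannot be constant on an interval. Thus $a(\cdot)$ has an inverse, which we write as $t=-\omega(a)$. Let $\bar\omega(a)$ be the mean value of $\omega$ on $[0,a]$. Then
\begin{equation}\label{Y}
0\leq-X_1(-\omega(a))\leq\int_{-\omega(a)}^0a(t)\,dt=a\bigl(\omega(a)-\bar\omega(a)\bigr).
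\end{equation}
Consider the definable function $g(a)\doteq\eta(m)/f'(m)$, where $m=A^{-1}(a)$. By (\ref{mU2}) we have $\omega=g-X_1/f'(m)$. From (\ref{23}) and (\ref{Y}) it follows that
$$g\leq\omega\leq g+\tfrac23(\omega-\bar\omega),\qquad\hbox{hence}\qquad\omega+2\bar\omega\leq3g.$$
In particular $g>0$ and $g(0+)=0$. The mean value $G(a)$ of $g$ on $[0,a]$ is definable, and
\begin{equation}\label{G}
G\leq\bar\omega,\qquad\qquad\omega\leq3g-2G=G+3aG'.
\end{equation}
Starting from $b(t)$ we construct $\tilde\omega,\tilde g,\widetilde G$, with the same properties. The difference $G-\widetilde G$ has a constant sign near zero. By symmetry we can assume $\widetilde G\leq G$.

\step{4.} Fix a value $z$ strictly between $K$ and $K'$. For $t\in J$ it is interior to a jump, located on a Lipschitz curve $Z(t)\leq X_k(t)$. Choose an R-time $r$ and an L-time $r'>r$, close to zero. Then $Z(r)=X_k(r)$, while $Z(r')=X_1(r')<X_k(r')$. Let $\rho\in[r,r')$ be the last time when $Z=X_k$. The left state $v$ at $X_k(\rho)$ is a limit of left-born values, so (\ref{hit}) holds. Set
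$$\alpha\doteq a(s)=f'(v),\qquad\qquad\beta\doteq b(\rho).$$
For $t\in(\rho,r']$, the left state $w$ at $X_k(t)$ is free and is a limit of right-born values. Hence $w\in K'$ and $f'(w)\leq-b(t)$. By Lemma~\ref{l:trap}(ii),
$$f(v)\geq\ell_w(v)\geq b(t)\operatorname{dist}(K,K').$$
On the other hand $f(v)\leq\alpha(v-v^*)$, and $f'$ has a zero of finite order at $v^*$. Letting $t\to\rho+$ we conclude that, for some fixed $\ve>0$ and all $r$ close to zero,
\begin{equation}\label{ab}
\beta\leq\alpha^{1+\ve}.
\end{equation}
By (\ref{hit}) and (\ref{Y}),
$$\beta|\rho|\ \geq\ X_k(\rho)\ \geq\ \alpha\,\bar\omega(\alpha)-\alpha|\rho|.$$
Since $|\rho|=\tilde\omega(\beta)$, by (\ref{G}) and (\ref{ab}) this yields
\begin{equation}\label{final}
\widetilde G(\alpha)\leq(1+\alpha^\ve)\,\tilde\omega(\beta).
\end{equation}
Such pairs $(\alpha,\beta)$ exist with $\alpha$ arbitrarily small.

\step{5.} The definable function $\kappa(b)\doteq b\,\widetilde G'(b)/\widetilde G(b)$ is positive and monotone near zero. Since $\widetilde G(0+)=0$, the integral $\int_0\kappa(b)\,db/b$ diverges. By definability, $\kappa(b)\geq b^{\ve/2}$ for small $b$.

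CASE 1: $\kappa$ is nondecreasing. Taking logarithms in (\ref{final}) and using (\ref{G}), we get
$$\kappa(\beta)\log\frac{\alpha}{2\beta}+\kappa(\alpha/2)\log2\ \leq\ \int_\beta^\alpha\frac{\kappa(b)}b\,db\ \leq\ 3\kappa(\beta)+\alpha^\ve.$$
This fails for small $\alpha$, because $\alpha/\beta\to\infty$ and $\kappa(\alpha/2)\geq(\alpha/2)^{\ve/2}$.

CASE 2: $\kappa$ is nonincreasing, so that $\kappa\geq\kappa_0>0$ near zero. As $\tilde g$ is increasing near zero, $\tilde\omega(\beta)\leq3\tilde g(\beta)\leq6\,\widetilde G(2\beta)$. By (\ref{final}),
$$\Bigl(\frac\alpha{2\beta}\Bigr)^{\kappa_0}\leq\frac{\widetilde G(\alpha)}{\widetilde G(2\beta)}\leq12,$$
which again fails for small $\alpha$.\eop

\section{Generic initial data}

For $f=0$ and $d=1$, the following lemma is essentially due to Le Gal \cite{LG}; see also Grigoriev \cite{Gr}. We follow Le Gal's proof, working over fields which contain the derivatives of the given flux. We use the transversality theorem in this form \cite{GG}: if $0$ is a regular value of a smooth map $(\xi,\theta)\mapsto\Phi(\xi,\theta)$, then it is a regular value of $\Phi(\cdot,\theta)$ for a dense set of parameters $\theta$.

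\begin{lemma}\label{l:gen}
Let $f\in\C^\infty(\R)$ belong to a quasianalytic class $\Q$. Let $\mathcal U$ be $\C^\infty(\R^d)$, $\C^\infty_b(\R^d)$, or the Schwartz space. Then, for all $h$ in a residual subset of $\mathcal U$, the functions $f$ and $h$ belong to a common quasianalytic class.
\end{lemma}

\noindent{\bf Proof.} {\bf 1.} For $c\in\R^r$, let $\mathbb F_c$ be the subfield of $\R$ generated by all numbers $c_i$ and $f^{(n)}(c_i)$, $n\geq0$. Given distinct points $p=(p_1,\dots,p_l)$ in $\R^d$, let $j^nh(p)\in\R^D$, with $D=D(l,n)$, be the list of the derivatives of $h$ of order $\leq n$ at these points. We claim that, for $h$ in a residual set,
\begin{equation}\label{trdeg}
\operatorname{trdeg}_{\mathbb F_c}\,\mathbb F_c\bigl(j^nh(p)\bigr)\ \geq\ D-r
\end{equation}
for all $r,l,n$, all $c\in\R^r$, and all $p$ whose coordinates are among the entries of $c$.

If (\ref{trdeg}) fails, there are $D-r-1$ entries $\zeta$ of $j^nh(p)$ such that each of the other entries is algebraic over $\mathbb F_c(\zeta)$. Each of these is then a simple root of a polynomial, whose coefficients are polynomials over $\mathbb Q$ in $\zeta$, in $c$, and in finitely many derivatives of $f$ at the $c_i$. There are countably many choices of indices and polynomials. For each choice, the pairs $(c,\xi)\in\R^r\times\R^D$ which satisfy these conditions, with distinct points $p=p(c)$, form a smooth manifold $\mathcal M$ of dimension $r+(D-r-1)=D-1$.

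Fix a compact set $\mathcal M_0\subset\mathcal M$. The set of all $h$ such that $j^nh(p)\neq\xi$ on $\mathcal M_0$ is open. To see that it is dense, take $h_1,\dots,h_\nu\in\C_c^\infty$ whose jets at $p$ span $\R^D$, for all $(c,\xi)$ in a neighborhood of $\mathcal M_0$. Monomials of bounded degree, multiplied by a cutoff, will do. On this neighborhood the map
$$(c,\xi,\theta)\ \mapsto\ j^n\Bigl(h+\sum_i\theta_ih_i\Bigr)(p)-\xi\ \in\R^D$$
has $0$ as a regular value. For a dense set of $\theta$, the same is true with $\theta$ held fixed. Since $\dim\mathcal M<D$, the value $0$ is then not attained. A countable intersection proves the claim.

\step{2.} Let $h$ satisfy (\ref{trdeg}). Consider the germs obtained from germs of $f$, of $h$ and of polynomials by finitely many compositions, local inversions, and operations
$$g\mapsto\frac{g-g|_{x_i=a}}{x_i-a}\,,$$
where $a$ is the $i$-th coordinate of the base point. A representative of such a germ has germs of the same kind at all nearby points. The functions having only such germs form a class which contains $f$ and $h$ and has all the required closure properties. It remains to show that a germ $g=E(h)$ obtained in this way vanishes if its Taylor series does.

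The expression $E$ involves the germs of $h$ at finitely many distinct points $p$. Let $c\in\R^r$ list the coordinates of all base points and the coefficients of all polynomials occurring in $E$. Each operation loses at most one derivative. Hence, for $q$ large, $E(\tilde h)$ is defined for every $\tilde h$ with $j^q\tilde h(p)=j^qh(p)$, with the same base points and the same Jacobians in the inversions. Each Taylor coefficient of $E(\tilde h)$ is a polynomial in the derivatives of $\tilde h$ of order $>q$ at $p$, with coefficients in $\mathbb F_c(j^qh(p))$.

The difference between $D(l,n)$ and the transcendence degree in (\ref{trdeg}) is nondecreasing in $n$ and bounded by $r$. Enlarging $q$, we can assume that it is constant for $n\geq q$. The derivatives of $h$ of order $>q$ at $p$ are then algebraically independent over $\mathbb F_c(j^qh(p))$. If $g$ has zero Taylor series, all the above polynomials must vanish identically. Thus every $E(\tilde h)$ has zero Taylor series.

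Finally, choose polynomials $\tilde h_\nu\to h$ in $\C^\infty$ near $p$, with $j^q\tilde h_\nu(p)=j^qh(p)$. For large $\nu$, the functions $E(\tilde h_\nu)$ are defined on a fixed ball around the base point, and they converge to $g$ there. They belong to $\Q$, hence they vanish on the whole ball. Therefore $g=0$.\eop

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}

{\bf 1.} In the setting of Theorem~\ref{t:1}, let $\mathcal D$ be the residual set in Lemma~\ref{l:gen}, with $d=1$. For $u_0\in\mathcal D$, the functions $f$ and $u_0$ lie in a common quasianalytic class. In the setting of Theorem~\ref{t:2}, we use the class of analytic functions. We work in the Pfaffian closure of the structure given by {\bf (D1)}.

Fix $T$ and $R$. By finite speed of propagation, we can replace $u_0$ by constants for $|x|>R+LT+1$ without changing the solution near $[0,T]\times[-R,R]$. Then $u_0$ is definable, hence piecewise monotone, and $\vp(0,\cdot)$ is definable. The standing assumptions of Section~2 are thus satisfied.

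\step{2.} Consider a slab and an endpoint $t^*$ as at the beginning of Section~4. We claim that the inner points of all laps are tame.

Two consecutive laps share an end value, and near this value both run through the same convex or concave interval $K$. An increasing lap has births only in convex intervals, and a decreasing lap only in concave intervals. For one of the two laps, all inner points with values interior to $K$ are therefore old, hence tame. The other lap then satisfies the hypothesis of Lemma~\ref{l:main} on this side, and we require that it be treated first.

This orients each edge of the path $1,2,\dots,N$. An oriented path has no cycles, so the laps can be listed in an order compatible with all these requirements. Applying Lemma~\ref{l:main} in this order proves the claim.

By Lemma~\ref{l:flat}, we obtain an interval $J$ and a definable set $\LL$ of dimension $\leq1$ such that, for each $t\in J$, one has $\chi(t,x)\in\LL$ for a dense set of $x$. The graph of $\vp$ over $J\times\R$ thus lies in the closure of the set $\Sigma(\LL)$ in (\ref{Sigma}), which has dimension $\leq2$. By Lemma~\ref{l:sheet} and continuity, $\vp$ is definable on $\overline J\times\R$.

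\step{3.} Let $t^*$ be the supremum of the times $t$ such that $\vp$ is definable on $[0,t]\times\R$, and suppose $t^*<\infty$. If $t^*>0$, step 2 applied to a slab ending at $t^*$ shows that $\vp$ is definable on $[0,t^*]\times\R$. If $t^*=0$, this holds by step 1. Applying step 2 to a slab starting at $t^*$, we contradict the definition of $t^*$. Hence $\vp$ is definable on $[0,T]\times\R$.

\step{4.} The one-sided derivatives $u(t,x\pm)$ of $\vp$ are definable as well. By {\bf (D1)} and {\bf (D3)}, the rectangle $[0,T]\times[-R,R]$ splits into finitely many $\C^\infty$ cells on which these functions are $\C^\infty$. This gives property (i) in the definition of a piecewise smooth solution. The jump set is definable and meets each line $t=\hbox{const}$ in a finite set. It is therefore a finite union of cells which are points or graphs $x=\gamma(t)$, proving (ii). After a further subdivision, the definable functions $f'(u^\pm)-\dot\gamma$ have constant sign on each graph, proving (iii). In the setting of Theorem~\ref{t:2}, all cells and functions can be taken analytic.\eop

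\section{Families of solutions depending on parameters}

We now consider initial data $u_0(x,\lambda)$ depending on a parameter $\lambda\in\R^n$. Degenerate interactions, such as three shocks meeting at a point, cannot be avoided in such families. However, the previous analysis allows interactions of any type, so no value of the parameter has to be discarded.

\begin{theorem}\label{t:3}
Assume {\bf (A)} and let $n\geq1$. For all $u_0$ in a residual subset of $\C_b^\infty(\R\times\R^n)$, the following holds. For every $\lambda\in\R^n$, the entropy solution with initial data $u_0(\cdot,\lambda)$ is piecewise smooth on every rectangle $[0,T]\times[-R,R]$.
\end{theorem}

\noindent{\bf Proof.} By Lemma~\ref{l:gen} with $d=n+1$, for a residual set of $u_0$ the functions $f$ and $u_0$ lie in a common quasianalytic class. Since the class is closed under composition, it contains $u_0(\cdot,\lambda)$ for every $\lambda$. Nothing else about the data was used in Section~6.\eop

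\noindent{\bf Remark.} The argument gives no explicit bound on the number of shock curves. Whether Theorem~\ref{t:1} holds for an open dense set of data with finitely many derivatives is not decided here.

\end{document}
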